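\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={6.0in,8.6in},centering,letterpaper]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{The KPZ Limit of Bistable Lattice Waves\\ in a Random Field of Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a planar wave of a bistable lattice differential equation as it crosses a dilute random field of obstacles on a cylinder of circumference $N$. The obstacles have a fixed size and strength, and their density is of order $1/N$. We prove that on the time scale $N^2$ the fluctuations of the front converge in law to the solution of the Kardar--Parisi--Zhang (KPZ) equation. The coefficient of the nonlinearity is always positive. The strength of the noise and the first correction to the wave speed are both given by one scattering coefficient, which is read off from the entire solution for a single obstacle. The proof combines an exact reduction to the arrival times of the front with a Cole--Hopf transformation and a cluster expansion.
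\end{abstract}

\section{Introduction}

Let $g$ be a bistable nonlinearity, such as $g(u)=u(1-u)(u-a)$, and consider the lattice differential equation (LDE)
\begin{equation}\label{eq:lde}
\dot u_x=\sum_{x'\sim x}(u_{x'}-u_x)+g(u_x)+\sum_{z\in\omega}[\mathcal D_z(u)]_x,\qquad x=(n,y)\in\Z^2 .
\end{equation}
The first sum runs over the four nearest neighbours of $x$. The term $\mathcal D_z$ is an obstacle placed at $z$, for example a hole in the lattice or a site where the reaction is inhibited. We call $n$ the row and $y$ the column of $x$. For $\omega=\emptyset$ we assume that there is a planar wave $\Phi(ct-n)$ with $c>0$.

We ask what becomes of this wave when $\omega$ is a sparse random set. We show that, after a diffusive rescaling, the position $\mathfrak h$ of the front obeys the KPZ equation
\begin{equation}\label{eq:kpz}
\partial_t\mathfrak h=\partial_y^2\mathfrak h+\lambda(\partial_y\mathfrak h)^2+\frac{\sigma}{\lambda}\,\dot{\mathcal W},
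\end{equation}
where $\dot{\mathcal W}$ is space-time white noise. Both $\lambda$ and $\sigma$ are expressed in terms of deterministic solutions of \eqref{eq:lde}.

\subsection*{Waves and Obstacles}
Berestycki, Hamel and Matano \cite{BHM} proved that a bistable front in $\R^d$ recovers its shape after passing a compact obstacle of suitable geometry. Our starting point is the lattice version of this theorem, due to Hoffman, Hupkes and Van Vleck \cite{HHV}. They constructed an entire solution that tends to the same planar wave as $t\to\pm\infty$. For recent work in periodic media see \cite{Sh}. Juki\'c and Hupkes \cite{JH1,JH2} described the relaxation of curved fronts on the unobstructed lattice by a discrete curvature flow, which they analysed through a Cole--Hopf transformation.

In the supremum norm the wave forgets a single obstacle. We will see that a trace remains nonetheless: a dent that spreads diffusively and whose mass, measured in the Cole--Hopf variable, tends to a constant $\alpha$. With a positive density of obstacles these dents accumulate and roughen the front.

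\subsection*{Fronts in Random Media}
Most rigorous work on fronts in multidimensional random media concerns laws of large numbers and bounds on the error. See \cite{LZ,ZZ} for ignition reactions and \cite{ArC,FI} for geometric motions. In one space dimension Nolen \cite{No} showed that the front fluctuates like a Brownian motion. In two dimensions, moving fronts have long been expected to follow the equation of Kardar, Parisi and Zhang \cite{KPZ}, and this is supported by experiments on reaction fronts in disordered media \cite{At}.

Equation \eqref{eq:kpz} has been derived from particle systems \cite{BG}, from directed polymers \cite{AKQ,Co}, and from growth models with thermal noise \cite{HQ,HS,GP,AdC}. In these models the height function, or its exponential, is part of the definition. To our knowledge, \eqref{eq:kpz} has not been derived before from a reaction-diffusion equation in a frozen random medium. Here the height has to be extracted from the solution, no invariant measure is known, and each obstacle is a perturbation of order one.

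\subsection*{The Program}
Our cylinder has $N$ columns and $O(1)$ obstacles per row, and we follow the front through $O(N^2)$ rows. Each obstacle shifts the mean position of the front by $O(1/N)$. The total drift is therefore of order $N$, while the fluctuations are of order one. The difficulty is that the average effect of an obstacle must be found with an error $o(1/N)$. We proceed in four steps.
\begin{itemize}
\item[(i)] We sample each column at the moment when the front reaches a given row. This turns \eqref{eq:lde} into an exact scalar recursion with exponentially decaying memory. The row index plays the role of time, so that the frozen disorder becomes independent in time.
\item[(ii)] After a Cole--Hopf transformation, the unobstructed recursion is the heat equation up to terms that carry four derivatives. This allows us to expand the effect of one obstacle to second order in the roughness of the incoming front.
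\item[(iii)] We average over the obstacles in a thin slab. The linear response and the pair interactions produce a multiple of the solution plus a discrete Laplacian. All other terms are small.
\item[(iv)] Martingale estimates keep the front smooth enough for (ii) and (iii) and identify the limit. As in \cite{BG}, we work with the stochastic heat equation.
\end{itemize}

\subsection*{Organization}
The results are stated in \S\ref{sec:mr}. Step (i) is carried out in \S\ref{sec:red} and step (ii) in \S\ref{sec:one}. In \S\ref{sec:apr} we control the sum of many dents, and \S\ref{sec:slab} contains step (iii). The main theorem is proved in \S\ref{sec:pf}, and \S\ref{sec:disc} lists what remains open.

\section{Main Results}\label{sec:mr}

\subsection{One Obstacle}
We impose the following conditions on the unobstructed equation.
\begin{itemize}
\item[(Hg)] The function $g$ is $C^\infty$-smooth, with $g(0)=g(1)=0$, $g'(0)<0$ and $g'(1)<0$. For some $a\in(0,1)$ we have $g<0$ on $(0,a)$ and $g>0$ on $(a,1)$.
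\item[(H$\Phi$)] There are $c>0$ and a profile $\Phi$ with $\Phi'>0$, $\Phi(-\infty)=0$, $\Phi(0)=\frac12$ and $\Phi(\infty)=1$, such that
\[
c\Phi'(\xi)=\Phi(\xi+1)+\Phi(\xi-1)-2\Phi(\xi)+g(\Phi(\xi)).
\]
\end{itemize}
By the results of Mallet-Paret \cite{MP}, the derivative $\Phi'$ decays exponentially, and the adjoint equation
\[
-c\Psi'(\xi)=\Psi(\xi+1)+\Psi(\xi-1)-2\Psi(\xi)+g'(\Phi(\xi))\Psi(\xi)
\]
has a positive, exponentially decaying solution with $\int\Psi\Phi'=1$. We set
\[
\lambda=\int_\R\Psi(\xi)\Phi''(\xi)\,d\xi .
\]

The obstacles $\mathcal D_z$ are the translates of one obstacle $\mathcal D_0$, on which we make two assumptions.
\begin{itemize}
\item[(HD)] We have $[\mathcal D_0(u)]_x=\sum_{x'\sim x}(\varsigma_{xx'}-1)(u_{x'}-u_x)+f_x(u_x)$, with $\varsigma_{xx'}\ge0$ and $f_x\in C_c^\infty(0,1)$. Apart from finitely many exceptions, $\varsigma_{xx'}=1$ and $f_x=0$. The obstacle is symmetric under $y\mapsto-y$.
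\item[(HU)] For $\omega=\{0\}$, the LDE \eqref{eq:lde} has an entire solution $0<U<1$ with $\dot U>0$ and
\[
U_x(t)-\Phi(ct-n)\to0\qquad\text{as }|x|+|t|\to\infty .
\]
\end{itemize}
The results in \cite{HHV} provide two classes of examples. The spectral condition required there always holds in the horizontal direction.

\emph{Holes.} Suppose that planar waves have positive speed in every direction. Let $K_{\rm obs}$ be a symmetric finite set that is directionally convex and has a connected complement, for instance a single site. By \cite[Thm.~2.3]{HHV}, the LDE on $\Z^2\setminus K_{\rm obs}$ with Neumann conditions has an entire solution with the properties listed in (HU). To write this LDE in the form \eqref{eq:lde}, take $\varsigma_{xx'}=0$ for $x\notin K_{\rm obs}$ and $x'\in K_{\rm obs}$, and let $\varsigma_{xx'}$ be a large constant for $x\in K_{\rm obs}$. The values on $K_{\rm obs}$ then do not influence the other sites. They solve a contracting cooperative system and follow their boundary values from $0$ to $1$.

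\emph{Inhibitory sites.} We call $\mathcal D_0\ne0$ inhibitory if $\varsigma\equiv1$ and $f_x\le0$ for all $x$. Let $U$ be the solution that equals the planar wave for $t\ll0$. It has $\dot U>0$. If the $f_x$ are not too large, then each $U_x$ eventually rises above the support of $f_x$. From then on $U$ solves the unobstructed LDE. Planar waves are stable under localized perturbations of any size \cite[Thm.~2.2]{HHV}, so (HU) holds.

The \emph{arrival time} of a solution $u$ at a site $x$ is $\tau(x)=\inf\{t:u_x(t)\ge\frac12\}$. Our first result describes the coefficients of the limiting equation.

\begin{thm}\label{thm:one}
Assume (Hg), (H$\Phi$), (HD) and (HU). Then $\lambda>0$. The arrival times $\tau_U$ of $U$ satisfy $\sup_y|n-c\tau_U(n,y)|=O(n^{-1/2})$ as $n\to\infty$, and the limit
\[
\alpha=\lim_{n\to\infty}\sum_{y\in\Z}\Big(e^{\lambda(n-c\tau_U(n,y))}-1\Big)
\]
exists. If the obstacle is inhibitory, then $\alpha<0$.
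\end{thm}

\subsection{Random Obstacles}
Fix $\vartheta>0$, $T>0$ and an integer $M$. We pose \eqref{eq:lde} on the cylinder $\Z\times\Z_N$. Each site in the rows $n\in M\Z\cap(0,cTN^2]$ is marked independently with probability $p=\vartheta/N$. To prevent overlaps, we let $\omega$ consist of the marks that have no other mark at a distance less than $M$. The density of marks is
\[
\rho=\frac{\vartheta}{MN}.
\]
Let $u$ be the unique solution that converges uniformly to $\Phi(ct-n)$ as $t\to-\infty$, and let $\tau$ be its arrival time.

Write $\mathbb T=\R/\Z$ and let $\mathcal Z$ be the It\^o solution of the stochastic heat equation
\begin{equation}\label{eq:she}
\partial_t\mathcal Z=\partial_y^2\mathcal Z+\sigma\mathcal Z\dot{\mathcal W}\quad\text{on }\mathbb T,\qquad \mathcal Z(0,\cdot)=1,\qquad \sigma=\alpha\sqrt{c\vartheta/M}.
\end{equation}
It is continuous \cite{Wa} and strictly positive \cite{Mu}. By definition, $\mathfrak h=\lambda^{-1}\log\mathcal Z$ is the Cole--Hopf solution of \eqref{eq:kpz} with flat initial data.

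\begin{thm}\label{thm:main}
Assume (Hg), (H$\Phi$), (HD) and (HU). There is $M_0$ such that the following holds for all $M\ge M_0$, $\vartheta>0$ and $T>0$. There are deterministic speeds
\begin{equation}\label{eq:speed}
c_N=c\Big(1+\frac{\alpha}{\lambda}\rho+o(\rho)\Big)
\end{equation}
and random functions $\mathfrak h_N\in C([0,T]\times\mathbb T)$ with the following properties as $N\to\infty$.
\begin{itemize}
\item[(i)] In probability,
\[
\max\Big|\,c\Big(\frac{n}{c_N}-\tau(n,y)\Big)-\mathfrak h_N\Big(\frac{n}{cN^2},\frac yN\Big)\Big|\to0 .
\]
The maximum is over all sites with $0\le n\le cTN^2$ at distance at least $\log N$ from $\omega$.
\item[(ii)] The functions $\mathfrak h_N$ converge in law in $C([0,T]\times\mathbb T)$ to $\mathfrak h$.
\end{itemize}
\end{thm}

The sites close to $\omega$ have to be left out in (i), because an obstacle changes the nearby arrival times by an amount of order one. Note that $g$, $\mathcal D_0$ and $M$ do not depend on $N$.

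\section{Phase Reduction}\label{sec:red}

In this section we derive an exact recursion for the phase $h(x)=n-c\tau(x)$. Objects on the cylinder are viewed as periodic objects on $\Z^2$. A \emph{configuration} is a subset of $M\Z\times\Z$ whose points are at least $M$ apart. For a field $h$ we write $h_n=h(n,\cdot)$. We let $\nabla$ and $\Delta$ be the forward difference and the discrete Laplacian in the variable $y$, and set
\[
H=e^{\Delta/c}.
\]

\begin{prop}\label{prp:red}
There are $\epsilon_*>0$ and $\eta_*>0$ such that for every $\delta>0$ there is $M_1$ with the following property. Let $M\ge M_1$. To each configuration $\omega$ and each site $x=(n,y)$ one can attach a functional $P_\omega(x;s)$. It is defined for fields $s$ with $\|s\|_\infty\le\epsilon_*$, depends only on the values of $s$ in the rows up to $n$, and satisfies the following.
\begin{itemize}
\item[(i)] The functionals are uniformly bounded in $C^6$. They are covariant under translations and under $y\mapsto-y$. They do not depend on $M$, and $P_\emptyset$ does not depend on $\delta$.
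\item[(ii)] If $(\omega,s)$ and $(\omega',s')$ agree within distance $d$ of $x$, then $|P_\omega(x;s)-P_{\omega'}(x;s')|\le C(\delta)e^{-\eta_*d}$.
\item[(iii)] We have $P_\emptyset(x;0)=0$ and $DP_\emptyset(x;0)\nabla h=[(H-1)h_n](y)$. For constant $s$ we have $P_\emptyset(x;s)=\lambda s^2/c+O(s^3)$.
\item[(iv)] Let $\omega$ lie in finitely many rows. Suppose that $\|h_n\|_\infty\to0$ as $n\to-\infty$ and that
\begin{equation}\label{eq:rec}
h(n+1,y)=h(n,y)+P_\omega(n,y;\nabla h)\qquad\text{for }n<n_1 .
\end{equation}
Then \eqref{eq:lde} has exactly one solution that tends uniformly to $\Phi(ct-n)$ as $t\to-\infty$. It satisfies $h(x)=n-c\tau(x)$ whenever $n\le n_1$ and $\dist(x,\omega)\ge M_1$.
\item[(v)] For $\omega=\{0\}$ there is a solution $h^*$ of \eqref{eq:rec} on $\Z^2$ with $|h^*|\le\delta$ and $h^*(x)\to0$ as $|x|\to\infty$. If $\|h^*_n\|_\infty=O(n^{-3/2})$ as $n\to\infty$, then $\sup_x|U_x(t)-\Phi(ct-n)|=O(t^{-3/2})$.
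\end{itemize}
\end{prop}

We modify $g$ away from $[0,1]$ so that it is bounded together with its derivatives, and fix $\mu>0$ with $g'<-\mu$ near $0$ and $1$. For small $\eta_1>0$, the functions $e^{\pm\eta_1(ct-n)}$ are super-solutions for $\dot v_x=\sum\varsigma_{xx'}(v_{x'}-v_x)-\mu v_x$. The comparison principle therefore gives $\min\{U,1-U\}\le Ce^{-\eta_1|ct-n|}$. By \eqref{eq:lde}, the time derivatives of $U$ obey the same bound. All this holds for the planar wave as well.

For large $R$, let $\chi(x,t)\in[0,1]$ equal one for $\max\{|x|,|t|\}\le R$ and zero for $\max\{|x|,|t|\}\ge R+1$, with time derivatives bounded independently of $R$. For $M>3R$ we define $\bar U$ by adding to $\Phi(ct-n)$, for each $z=(n_z,y_z)\in\omega$, the translate of $\chi\cdot(U-\Phi)$ by $z$ in space and by $n_z/c$ in time. By (HU), the residual of $\bar U$ in \eqref{eq:lde} tends to zero uniformly as $R\to\infty$. It is also $O(e^{-\eta_1|ct-n|})$. In addition, $\partial_t\bar U_{k,y}(k/c)$ has a positive lower bound that is independent of $k$, $y$, $\omega$ and large $R$.

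We will sample column $y$ at the time $(k-h_k(y))/c$, where $h_k(y)$ is fixed by the requirement that the sample agrees with $\bar U(k/c)$ in row $k$. The difference between the sample and $\bar U(k/c)$ then lies in
\[
\mathcal Y_k=\big\{v:\Z^2\to\R\ :\ v(k,\cdot)=0,\ \ \|v\|=\sup e^{\eta_2|n-k|}|v(n,y)|<\infty\big\},
\]
where $0<\eta_2\le\eta_1/2$ is chosen below. Let $\varsigma$ and $f$ now denote the coefficients for the configuration $\omega$. The functions $\tilde u_x(t)=u_x(t+(k-h_k(y))/c)$ solve
\begin{equation}\label{eq:async}
\begin{aligned}
\partial_t\tilde u_x(t)&=\sum_{x'\sim x}\varsigma_{xx'}\Big[\tilde u_{x'}\Big(t+\frac{h_k(y')-h_k(y)}{c}\Big)-\tilde u_x(t)\Big]+(g+f_x)(\tilde u_x(t)),\\
\tilde u(0)&=\bar U(k/c)+v .
\end{aligned}
\end{equation}
This problem involves $h_k$ only through $s=\nabla h_k$.

\begin{lem}\label{lem:step}
For large $R$, small $s\in\ell^\infty(\Z)$ and small $v\in\mathcal Y_k$, problem \eqref{eq:async} has a solution on $\R$, unique among functions of a fixed exponential growth in $t$. There is a unique small $\pi=\pi_k(s,v)\in\ell^\infty(\Z)$ for which
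\[
V_k(s,v)(x)=\tilde u_x\big((1-\pi(y))/c\big)-\bar U_x\big((k+1)/c\big)
\]
belongs to $\mathcal Y_{k+1}$. The maps $\pi_k$ and $V_k$ are bounded in $C^6$ on a fixed ball, uniformly in $k$, $\omega$ and $R$. Their values at $(0,0)$ tend to zero as $R\to\infty$. Their first derivatives are also bounded and Lipschitz continuous as operators in the norms
\[
|v|_{y_0}=\sup e^{-\eta_2|y-y_0|}|v(n,y)|,\qquad y_0\in\Z .
\]
\end{lem}
\begin{proof}
Write \eqref{eq:async} as an integral equation for $\tilde u-\bar U(k/c+\cdot)$ and use the weight $e^{-\nu|t|}$ in time. For $\|s\|_\infty\le c/\nu$, the right-hand side has Lipschitz constant $C/\nu$. Since only neighbouring sites are coupled, this remains true in the presence of any spatial weight whose logarithm is $1$-Lipschitz. We therefore have a contraction for large $\nu$.

The derivatives with respect to $t$, $s$ and $v$ solve linear equations with the same contraction property, once $\nu$ is replaced by a fixed multiple and the ball is reduced accordingly. Smoothness now follows from the standard argument for contractions on a scale of spaces \cite{VG}. At $(s,v)=(0,0)$ the only forcing is the residual of $\bar U$. The lower bound on $\partial_t\bar U_{k+1,y}((k+1)/c)$ allows us to find $\pi$ from the implicit function theorem.
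\end{proof}

\begin{lem}\label{lem:stab}
Write $\mathcal A_k=\partial_vV_k(0,0)$. There are $\eta_2>0$, $C$ and $\theta<1$ such that for all large $R$ and $M>3R$ we have $\|\mathcal A_{k+j-1}\cdots\mathcal A_k\|\le C\theta^j$. This holds both in the norms of the spaces $\mathcal Y_k$ and in the norms $|\cdot|_{y_0}$.
\end{lem}
\begin{proof}
Let $\mathcal T$ be the flow of $\dot v_n=v_{n+1}+v_{n-1}-2v_n+g'(\Phi(ct-n))v_n$ on $\ell^\infty(\Z)$ over the interval $[0,1/c]$, followed by a shift of one site. It has a strictly positive kernel. It fixes $\Phi'(-n)$, and its adjoint fixes $\Psi(-n)$. Replacing $g'$ by $\min\{g',-\mu\}$ changes $\mathcal T$ by a compact operator, so its essential spectral radius is less than one.

If $\mathcal Tv=\zeta v$ with $|\zeta|\ge1$, then $|v|\le\mathcal T|v|$, and pairing with $\Psi$ forces equality. Hence $v$ is a multiple of a strictly positive vector and $\zeta=1$. It follows that the eigenspace is one-dimensional, and the pairing with $\Psi$ excludes a Jordan block. Thus $\|\Pi\mathcal T^j\|\to0$, where $\Pi$ is the projection along $\Phi'(-n)$ onto $\{v_0=0\}$. We fix $j$ with $\|\Pi\mathcal T^j\|\le\frac18$ and $e^{-\mu j/c}\le\frac18$.

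Up to an error that vanishes as $R\to\infty$, the operator $\mathcal A_k$ is the linearized flow along $\bar U$, followed by a projection along $\partial_t\bar U$ in each column. Its kernel decays at a fixed exponential rate. Without obstacles, the product of $j$ such operators is $H^j\Pi\mathcal T^j$ up to a shift.

Suppose now that no obstacle lies within $d$ rows of row $k$. By (HU), $\bar U$ is uniformly close to the planar wave during the next $j$ steps if $d$ is large. At sites with $|n-k|\le d/2$ the product is therefore close to the unobstructed one. At the other sites the projections contribute little, and the linearized flow decays at rate $\mu$ by the maximum principle. For a large $d$ that is independent of $R$, the product thus has norm at most $\frac14$ on $\ell^\infty$.

The weights change this norm by $O(\eta_2)$, so it stays below $\frac12$ for small $\eta_2$. In each period of $M$ rows only $O(d)$ steps remain. They cost a fixed factor, which is absorbed when $M$ is large.
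\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:red}]
By the two lemmas and the implicit function theorem, the equation $v_{k+1}=V_k(s_k,v_k)$ has a unique small solution $(v_k)_{k\in\Z}$ whenever $\|s\|_\infty\le\epsilon_*$. Here $\epsilon_*$ does not depend on $R$. The solution is bounded in $C^6$ as a function of $s$, and $v_k$ depends only on the $s_{k'}$ with $k'<k$. We set $P_\omega(k,y;s)=\pi_k(s_k,v_k)(y)$, which gives (i).

For (ii) we may assume $d\gg R$. The difference of the two sequences $(v_k)$ solves a linear recursion with coefficients close to $\mathcal A_k$ and with a bounded forcing. During the last $d/4$ steps this forcing is exponentially small in $d$ in the norm $|\cdot|_{y}$. Indeed, it originates either in distant columns or at obstacles in distant rows. At the latter, $\tilde u$ is exponentially close to $0$ or $1$, so that $\mathcal D_z(\tilde u)$ is exponentially small. Lemma \ref{lem:stab} now gives (ii).

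The unobstructed LDE, linearized at the wave, is solved by $\Phi'(ct-n)[e^{t\Delta}h](y)$. This gives the formula for $DP_\emptyset$ and shows that $v=O(\|s\|_\infty^2)$. If $s$ is constant, then uniqueness implies that $\tilde u_x(t)=\Phi_s(c_st-n)$ at step $k=0$, with $c_s=c/(1-P_\emptyset)$ and $\Phi_s=\Phi+O(s^2)$. Equation \eqref{eq:async} then reads
\[
c_s\Phi_s'=\Phi_s(\cdot+1)+\Phi_s(\cdot-1)-2\Phi_s+g(\Phi_s)+s^2\Phi''+O(s^3).
\]
Subtracting the equation for $\Phi$ and integrating against $\Psi$ gives $c_s=c+\lambda s^2+O(s^3)$. This proves (iii).

In (iv), the solutions of \eqref{eq:async} for consecutive $k$ describe one solution $u$ of \eqref{eq:lde}, by uniqueness. It tends to the planar wave as $t\to-\infty$. Away from $\omega$ we have $\bar U_x(n/c)=\frac12$, and $u_x$ stays $C^1$-close to a time shift of the wave up to the sampling time. That time is therefore the first at which $u_x=\frac12$.

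Uniqueness of $u$ follows as in \cite{FM} and \cite[\S6]{HHV}. For $t_0\le t\le t_1\ll0$ and suitable $C$ and $\mu'>0$, the functions $u(t\pm C\epsilon(1-e^{-\mu'(t-t_0)}))\pm\epsilon e^{-\mu'(t-t_0)}$ are super- and sub-solutions. One lets $t_0\to-\infty$ and then $\epsilon\to0$.

For (v), we sample $U$ as described above. By (HU) the resulting $h^*$ and $v_k$ are uniformly small for large $R=R(\delta)$, and $h^*$ vanishes at infinity. The last claim follows from Lemma \ref{lem:stab} and the bound $\|V_k(s,0)\|_\infty\le C(\|s\|_\infty+e^{-\eta_1k})$, which holds for large $k$.
\end{proof}

\section{The Effect of One Obstacle}\label{sec:one}

In this section we estimate the change in the phase that is caused by one additional obstacle. We first show that the Cole--Hopf transformation is non-degenerate. The argument is a lattice version of an identity for time-periodic eigenvalue problems due to Liu, Lou, Peng and Zhou \cite{LLPZ}.

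\begin{lem}\label{lem:lambda}
We have $\lambda>0$.
\end{lem}
\begin{proof}
Write $\phi=\Phi'$, $\zeta=\log(\phi/\Psi)$ and $\mathcal J(\xi)=\Psi(\xi)\phi(\xi+1)-\phi(\xi)\Psi(\xi+1)$. The equations for $\phi$ and $\Psi$ give $c(\phi\Psi)'=\mathcal J-\mathcal J(\cdot-1)$.

The function $e^{C\xi}\phi$ is increasing, and integrating the equation gives $\phi(\xi)\ge C^{-1}\phi(\xi+\frac12)$. The same holds for $\Psi(-\xi)$. Hence $\zeta$ grows at most linearly, and we may compute
\[
2\lambda=\int(\Psi\phi'-\phi\Psi')=-\int(\phi\Psi)'\zeta=\frac1c\int\mathcal J(\xi)\big(\zeta(\xi+1)-\zeta(\xi)\big)\,d\xi .
\]
The two factors in the last integrand have the same sign. If the integral vanished, then $\mathcal J\equiv0$ and $\phi\Psi$ would be constant, which is impossible.
\end{proof}

In terms of $Z=e^{\lambda h}$, the recursion \eqref{eq:rec} becomes
\begin{equation}\label{eq:Z}
Z_{n+1}=HZ_n+G_\omega(Z)_n,\qquad G_\omega(Z)(x)=Z(x)F_\omega(x;\nabla h),
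\end{equation}
where
\[
F_\omega(x;\nabla h)=e^{\lambda P_\omega(x;\nabla h)}-\sum_{y'}H(y'-y)e^{\lambda(h(n,y')-h(n,y))}.
\]
Note that $G_\omega$ is homogeneous of degree one.

By interpolation between (i) and (ii) of Proposition \ref{prp:red}, there is $\eta>0$, independent of $\delta$, with the following property. For $j\le4$ and $\|s\|_\infty\le\epsilon_*/2$,
\begin{equation}\label{eq:ker}
|\partial_{s(x_1)}\cdots\partial_{s(x_j)}F_\omega(x;s)|\le Ce^{-\eta\sum_i|x_i-x|}.
\end{equation}
The same bound holds for $F_\omega-F_{\omega'}$, with the extra factor $e^{-\eta\dist(x,\omega\triangle\omega')}$.

We fix $\eta_0=\eta/100$ and then $\gamma$, $\epsilon_1$ and $\delta$, each sufficiently small in terms of its predecessors. Constants $C$ may depend on these choices, but not on $N$. A positive field is \emph{admissible} if $|Z(x')-Z(x)|\le\epsilon_1Z(x)$ for all $x'\sim x$. Let $\partial$ be the backward difference in $n$. For $r\ge1$ we define
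\[
[Y]_{x,r}=\sup_{x':\,n'\le n}\ \max_{1\le i+2j\le3}e^{-\eta_0|x'-x|}\,r^{i+2j}|\nabla^i\partial^jY(x')|,\qquad \|Y\|_{x,r}=|Y(x)|+[Y]_{x,r}.
\]

When an obstacle is added at $z$, we use coordinates $x=(k,y)$ centred at $z$ and write $k_\pm=\max\{\pm k,0\}$. We then set
\[
r=r(k)=\sqrt{1+k_+},\qquad w(x)=e^{-\gamma(k_-+|y|/r)},\qquad \beta(B)=\sup_x r^{-1}w(x)\|B\|_{x,r}.
\]
For finite $\omega$, a contraction argument with the weight $w^7$ gives a solution $Z^\omega=1+O(w^7)$ of \eqref{eq:Z} for $n\ll0$. We continue it for as long as it stays admissible. By Proposition \ref{prp:red}(iv) it describes the true arrival times. In particular,
\[
Z^{\{0\}}=1+K_0,\qquad K_0=e^{\lambda h^*}-1 .
\]

On the cylinder we set $\ell=\lfloor N^{2/5}\rfloor$ and use the parabolic distances
\[
d(x,x')=1+|n-n'|^{1/2}+|y-y'|,\qquad \dd(x)=\min_{z\in\omega}d(x,z).
\]
Given a constant $C_1$, we write $b(x)=C_1\dd(x)^{-2}+N^{-5/9}$. A positive multiple $Z$ of $Z^\omega$ is called \emph{tame} up to a given row if the following two bounds hold up to that row.
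\begin{itemize}
\item[(T1)] $|\log Z(x)-\log Z(x')|\le\epsilon_1/4$ whenever $d(x,x')\le2\ell$.
\item[(T2)] $[Z]_{x,r}\le r\,b(x)Z(x)$ whenever $1\le r\le\min\{\dd(x),2\ell\}$.
\end{itemize}
A quantity is \emph{negligible} if it is $O(N^{-j})$ for every $j$.

\begin{prop}\label{prp:kick}
For every $C_1$ the following holds for large $M$ and $N$, with constants $C$ independent of both. Let $\omega\cup\{z\}$ be a configuration on the cylinder, with $\omega$ contained in the rows $k\le0$. Let $Z$ be a multiple of $Z^\omega$ that is tame up to a row $k_1\le2\ell^2$ and has $\frac12\le Z(z)\le2$. Then the same multiple of $Z^{\omega\cup\{z\}}$ exists up to row $k_1$. We write it as $Z+K$ and call $K$ the kick of $z$. It satisfies the following bounds for $k\le k_1$.
\begin{itemize}
\item[(i)] $\|K-Z(z)K_0\|_{x,r}\le Cb(z)r^{-1}w^5\le\delta r^{-1}w^5$.
\item[(ii)] If $(\omega',Z',K')$ is a second such triple and $d=\dist(z,\omega\triangle\omega')$, then
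\[
\|K-K'\|_{x,r}\le C\big(\beta(Z-Z')+e^{-\sqrt d/C}\big)r^{-1}w^5 .
\]
\item[(iii)] $|K-\Lambda[Z]|\le Cb(z)^2r^{-1}\log(1+r)\,w$.
\end{itemize}
Here $\Lambda$ is a linear map that does not depend on $\omega$ or $Z$ and commutes with $y\mapsto-y$. It satisfies $|\Lambda[B]|\le C\beta(B)r^{-1}w^5$, and $\Lambda[1]-K_0$ is negligible.
\end{prop}

The proof rests on the fact that $G_\emptyset$ carries four derivatives.

\begin{lem}\label{lem:nf}
Let $r\ge1$ and let $Z$ be admissible with $[Z]_{x,r}\le C_0Z(x)$. Then, with $C=C(C_0)$,
\begin{align}
|G_\emptyset(Z)(x)|&\le Cr^{-4}[Z]_{x,r}^2/Z(x),\label{eq:G0}\\
|D^jG_\emptyset(Z)[Y_1,\dots,Y_j](x)|&\le Cr^{-4}Z(x)^{1-j}\textstyle\prod_i\|Y_i\|_{x,r},\qquad 1\le j\le3.\label{eq:G1}
\end{align}
For $0\le j\le3$, the difference $G_\omega-G_{\omega'}$ obeys \eqref{eq:G1} with $e^{-\eta\dist(x,\omega\triangle\omega')}$ in place of $r^{-4}$. Finally, $|DG_\emptyset(Z)[Y](x)|\le C_*\epsilon_1\|Y\|_{x,1}$, where $C_*$ does not depend on $\gamma$, $\epsilon_1$ or $\delta$.
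\end{lem}
\begin{proof}
Write $F=F_\emptyset(x;\cdot)$. Proposition \ref{prp:red}(iii) gives $F(0)=0$ and $DF(0)=0$. Since $\sum_yH(y)e^{\lambda sy}=1+\lambda^2s^2/c+O(s^4)$, it also gives $D^2F(0)[1,1]=0$. The reflection in column $y$ changes the sign of a constant slope and fixes the slope $\mathsf y(x')=y'-y+\frac12$. Hence
\[
D^2F(0)[1,\mathsf y]=0,\qquad D^3F(0)[1,1,1]=0 .
\]

Say that a field $e$ has size $S$ if
\[
e=r^{-1}e_0+r^{-2}e_1\mathsf y+r^{-3}e_2,
\]
with constants $|e_0|,|e_1|\le S$ and with $|e_2(x')|\le Se^{\eta|x'-x|/2}$. By the discrete Taylor and Leibniz formulas, $s=\nabla h$ has size $C[Z]_{x,r}/Z(x)$. Likewise, the difference $\nabla$ of a product of factors $Y_i/Z$ has size $C\prod(\|Y_i\|_{x,r}/Z(x))$. These are the fields to which the derivatives of $F$ are applied when $G_\emptyset$ is differentiated.

Now expand these derivatives around $s=0$, with a remainder that involves $D^4F$. Every term of degree at most three in $r^{-1}$ vanishes by the identities above. The other terms are bounded by \eqref{eq:ker}. This proves \eqref{eq:G0} and \eqref{eq:G1}. The last two claims follow directly from \eqref{eq:ker}, $F(0)=0$ and $DF(0)=0$.
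\end{proof}

We use the standard heat kernel bounds
\begin{equation}\label{eq:heat}
|\nabla^iH^k(y)|\le Cr(k)^{-1-i}e^{-|y|/r(k)},\qquad 0\le i\le3,\quad k\ge0 .
\end{equation}
They also hold on $\Z_N$ for $k=O(N^2)$.

\begin{lem}\label{lem:lin}
Let $\iota\in\{0,1\}$ and $1\le q\le7$, and let $M$ be large in terms of a constant $C'$. Suppose that $Y_{k+1}=HY_k+f_k$, that $Y=O(w^q)$ for $k\le0$, and that
\[
|f(x)|\le a_k\|Y\|_{x,r}+\nu r^{\iota-4}w^q .
\]
Assume that $a_k\le C'r^{-4}$ for $k>0$ and $a_k\le C_*\epsilon_1+C'e^{-\eta\dist(k,M\Z)}$ for $k\le0$. Then
\[
\|Y\|_{x,r}\le C\nu r^{\iota-1}w^q,\qquad |Y|\le C\nu r^{-1}\log(1+r)\,w^q .
\]
\end{lem}
\begin{proof}
For $k\le0$ let $m_k=\sup_{k'\le k,\,y}e^{q\gamma|y|}|Y(k',y)|$. Then
\[
m_{k+1}\le\big(1+O(\gamma^2)+O(a_k)\big)m_k+\nu e^{q\gamma k}.
\]
By our choice of $\gamma$, $\epsilon_1$ and $M$, a product of $j$ consecutive factors is at most $Ce^{\gamma j/2}$. Hence $m_k\le C\nu e^{q\gamma k}$, which is the claim for $k\le0$.

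For $k>0$ we use Duhamel's formula from row $0$. Consider first a source bounded by $r^{\iota-4}w^q$. By \eqref{eq:heat}, the rows $k'\le k/2$ and the rows $k'>k/2$ contribute to $|\nabla^iY(k,y)|$ at most
\[
Cr^{-1-i}w^q\sum_{k'\le k}r(k')^{\iota-3}\qquad\text{and}\qquad Cr^{\iota-4}w^q\sum_{k'\le k}r(k')^{-i},
\]
respectively. For $0\le i\le3$, both are bounded by $Cr^{\iota-1-i}w^q$. For $i=0$, both are also bounded by $Cr^{-1}\log(1+r)w^q$. The differences $\partial Y$ and $\nabla\partial Y$ are then read off from the equation.

Let $m'_k$ be the supremum of $r^{1-\iota}w^{-q}\|Y\|_{x,r}$ up to row $k$. We have shown that
\[
m'_{k+1}\le C\nu+C\max_{0\le k'\le k}m'_{k'}/r(k').
\]
Since $r(k')\to\infty$, this gives $m'_k\le C\nu$. Thus $|f|\le C\nu r^{\iota-4}w^q$, and both claims follow.
\end{proof}

\begin{lem}\label{lem:K0}
There is a constant $C_2$ such that $\|K_0\|_{x,r}\le C_2r^{-1}w^7$ on $\Z^2$.
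\end{lem}
\begin{proof}
Let $k_2$ be large. Write $S_k$ for the supremum of $\|K_0\|_{x,r(k'-k_2)}$ over the sites $x$ in the rows $k_2\le k'\le k$. As long as $S_k\le1$, Duhamel's formula from row $k_2$ and \eqref{eq:G0} give $S_{k+1}\le CS_k^2+o(1)$. The term $o(1)$ and $S_{k_2}$ tend to zero as $k_2\to\infty$, because $h^*$ vanishes at infinity. Hence $S_k\le1$ for all $k$, and $[K_0]_{x,r}$ is bounded.

Lemma \ref{lem:nf} therefore applies on the segment from $1$ to $1+K_0$. Since $|G_{\{0\}}(1)|\le Ce^{-\eta|x|}$, Lemma \ref{lem:lin} gives the result.
\end{proof}

For $k\le2\ell^2$ we may now regard $K_0$ as a function on the cylinder, at the price of a negligible error.

\begin{proof}[Proof of Proposition \ref{prp:kick}]
By homogeneity we may take $Z(z)=1$ in (i) and (iii). Write $\langle x\rangle=1+k_-+|y|/r$. Condition (T1) gives $|\log(Z(x)/Z(z))|\le\epsilon_1\langle x\rangle$. Since $r\le\dd(x)$, we have $\dd(z)\le C\langle x\rangle\dd(x)$, and therefore
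\begin{equation}\label{eq:bb}
b(x)\le C\langle x\rangle^2b(z).
\end{equation}
We sum the bounds in (T2) along the path that runs from $z$ to $(k,0)$ and then to $x$. This yields
\begin{equation}\label{eq:beta}
\beta(Z-Z(z))\le Cb(z).
\end{equation}

The kick solves $K_{k+1}=HK_k+\mathcal N_\omega(Z,K)_k$, where
\[
\mathcal N_\omega(Z,K)=\big[G_\omega(Z+K)-G_\omega(Z)\big]+\big(G_{\omega\cup\{z\}}-G_\omega\big)(Z+K).
\]
We argue by induction on the row, and assume that the bound by $\delta r^{-1}w^5$ in (i) holds so far. Since $|K_0|\le2\lambda\delta$, all fields on the segments used below are then admissible. They also satisfy the hypothesis of Lemma \ref{lem:nf}, with $C_0$ depending only on $C_1$ and $C_2$. The derivative $D_K\mathcal N_\omega$ thus obeys the conditions on $a_k$ in Lemma \ref{lem:lin}. That lemma first gives $\|K\|_{x,r}\le Cr^{-1}w^7$. Lemma \ref{lem:nf} then gives
\begin{equation}\label{eq:N}
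\begin{aligned}
|D_Z^j\mathcal N_\omega[B,\dots,B]|&\le Cr^{-5}w^{7-j}\|B\|^j_{x,r},\qquad j=0,1,2,\\
|D_ZD_K\mathcal N_\omega[B,Y]|+|D_K^2\mathcal N_\omega[B,Y]|&\le Cr^{-4}w^{-1}\|B\|_{x,r}\|Y\|_{x,r}.
\end{aligned}
\end{equation}
We also have $|\mathcal N_\omega-\mathcal N_{\omega'}|\le Cw^{-1}e^{-\eta\max\{k,\,d-|x|\}}$. A geometric mean with the case $j=0$ of \eqref{eq:N} shows that
\begin{equation}\label{eq:N2}
|\mathcal N_\omega-\mathcal N_{\omega'}|\le Ce^{-\sqrt d/C}r^{-4}w^5 .
\end{equation}

Hence $K-K'$ satisfies the hypotheses of Lemma \ref{lem:lin} with $\iota=0$, $q=5$ and $\nu=C\beta(Z-Z')+Ce^{-\sqrt d/C}$. This proves (ii). The choice $(\omega',Z',K')=(\emptyset,1,K_0)$ and \eqref{eq:beta} give the first inequality in (i). Since $b(z)\le C_1/M+N^{-5/9}$, the second inequality holds for large $M$ and $N$. This closes the induction.

Let $Y=\Lambda[B]$ be the solution, decaying as $k\to-\infty$, of
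\[
Y_{k+1}=HY_k+D\mathcal N_\emptyset(1,K_0)[B,Y]_k .
\]
The bound on $\Lambda$ follows from \eqref{eq:N} and Lemma \ref{lem:lin}. Homogeneity identifies $\Lambda[1]$ with $K_0$. Finally, $K-K_0-\Lambda[Z-1]$ is driven by $\mathcal N_\omega-\mathcal N_\emptyset$ and by the second order Taylor remainder of $\mathcal N_\emptyset$ at $(1,K_0)$. By (i) and \eqref{eq:beta}--\eqref{eq:N2}, these terms are bounded by $Cb(z)^2r^{-3}w^3$. Lemma \ref{lem:lin} with $\iota=1$ gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
For large $n$ we have $K_0(n,y)=e^{\lambda(n-c\tau_U(n,y))}-1$, so the decay rate follows from Lemma \ref{lem:K0}. That lemma and Lemma \ref{lem:nf} give $\sum_y|G_{\{0\}}(1+K_0)(n,y)|\le Cn^{-5/2}$. Since $H$ preserves sums, $\sum_yK_0(n,y)=\alpha+O(n^{-3/2})$ for some $\alpha$.

Let the obstacle be inhibitory. Then $e_x=\Phi(ct-n)-U_x$ is non-negative, and it is positive for large $t$. Thus $K_0(n,\cdot)\le0$ for large $n$, and $\alpha\le0$. Suppose that $\alpha=0$. Then $\sum_y|K_0(n,y)|=O(n^{-3/2})$, so $\|e(t)\|_\infty=O(t^{-3/2})$ by Proposition \ref{prp:red}(v).

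Consider $m(t)=\sum_x\Psi(ct-n)e_x(t)$. The equation for $\Psi$ gives $\dot m\ge-C\|e\|_\infty m$, so $m$ stays bounded away from zero. On the other hand, the comparison principle gives $e_x(t)\le Ce^{Ct-|y|}$. Together with the uniform bound this implies $m(t)=O(t^{-1/2})$, a contradiction.
\end{proof}

\section{A Priori Bounds}\label{sec:apr}

In this section we show that the solution is tame for as long as a smoothed version of it obeys three simple bounds. Besides $\ell=\lfloor N^{2/5}\rfloor$, we use the scales
\[
L=M\lceil N^{1/100}\rceil,\qquad r_*=N^{7/20},\qquad s_j=N^{-2/3}r_*^{1-j}\quad(j=1,2,3).
\]
Note that $s_3=N^{-41/30}$ and $s_1s_3=N^{-2-1/30}$.

\emph{Slab $m$} consists of the rows $mL<n\le(m+1)L$. Let $\mathcal F_m$ be generated by the marks in the rows $n\le mL$, and let $Z^m$ be the solution $Z^\omega$ that contains only the obstacles in these rows. For $m\le0$ we have $Z^m=1$. We let this solution run for $\ell^2$ further rows and define
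\[
n_m=mL+\ell^2,\qquad W_m=e^{-\kappa mL}Z^m_{n_m}.
\]
The deterministic constant $\kappa=O(1/N)$ is chosen in \S\ref{sec:pf}.

Set $J=100$. By binomial tail bounds, the following three conditions hold with probability $1-O(N^{-2})$. Condition (C3) fails with probability $O(N^{-40})$.
\begin{itemize}
\item[(C1)] Every rectangle of $V$ sites contains at most $(1+V/N)\log^2N$ marks.
\item[(C2)] Every set $\{x':d(x,x')\le N^{3/10}\}$ contains at most $J$ marks.
\item[(C3)] In each slab, any $\sqrt N$ consecutive columns contain at most $J$ marks.
\end{itemize}
Fix $A>2$. We call $m\ge0$ \emph{good} if the marks in the rows $n\le mL$ obey (C1)--(C3), and if for all $0\le m'\le m$ the function $W_{m'}$ exists and satisfies
\begin{equation}\label{eq:good}
A^{-1}\le W_{m'}\le A,\qquad \|\nabla W_{m'}\|_\infty\le s_1,\qquad \|\nabla^3W_{m'}\|_\infty\le s_3 .
\end{equation}
Constants $C_A$ may depend on $A$, $M$, $\vartheta$ and $T$. We write $X\lesssim Y$ for $X\le C_A(\log N)^CY$.

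\begin{prop}\label{prp:apr}
There are $C_1$ and $M_0$, independent of $A$, $\vartheta$ and $T$, such that the following holds for $M\ge M_0$ and large $N$. Let $m$ be good. Add to the obstacles of $Z^m$ any configuration in slab $m$ that obeys (C3). Then the resulting solution $Z$ exists and is tame up to row $n_{m+1}$. For $0\le m'\le m$ and $|n-m'L|\le L$ it satisfies
\begin{equation}\label{eq:ZW}
|e^{-\kappa m'L}Z(x)-W_{m'}(y)|\le C_A\big(\dd(x)^{-1}+N^{-1/6}\big).
\end{equation}
In addition, the term $G$ in the equation \eqref{eq:Z} for $Z^m$ obeys
\begin{equation}\label{eq:Gsmall}
e^{-\kappa mL}|G(Z^m)(x)|\le C_As_1s_3,\qquad n_m\le n\le n_{m+1}.
\end{equation}
\end{prop}
\begin{proof}
We use induction on $m$ and on the number of obstacles, which we add in the order of their rows. Proposition \ref{prp:kick} thus applies to each kick that occurs. A kick from slab $m'$ is controlled up to row $n_{m'+1}$.

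\emph{Step 1: the old obstacles.} Write $\tilde Z=e^{-\kappa mL}Z^m$. We claim that in the rows $n_m\le n\le n_{m+1}$, the function $\tilde Z_n$ obeys \eqref{eq:good} with $2A$, $2s_1$ and $2s_3$ in place of $A$, $s_1$ and $s_3$, and that \eqref{eq:Gsmall} holds.

In the preceding $L$ rows, $Z^m$ is the sum of $Z^{m-1}$, for which the claim is known, and of the kicks from slab $m-1$. By (C3), at most $J$ of these kicks matter at any site. They contribute $C_A\ell^{-1-i-2j}\ll s_{i+2j}$ to $\nabla^i\partial^j\tilde Z$.

Suppose that the claim holds up to some row. Interpolation gives $|\nabla^2\tilde Z|\le Cs_2$, and \eqref{eq:Z} bounds the differences in $n$. Hence $[\tilde Z]_{x,r_*}\le Cr_*s_1$. Now \eqref{eq:G0} gives \eqref{eq:Gsmall}, because the obstacles are at least $\ell^2$ rows away. Since $H$ contracts the supremum norm and $Ls_1s_3\ll s_3$, the claim extends to the next row. As a consequence,
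\begin{equation}\label{eq:old}
[Z^m]_{x,r}\le C_A\,r\,\ell^2s_3\,Z^m(x)\le C_A\,r\,N^{-17/30}Z^m(x),\qquad 1\le r\le2\ell,
\end{equation}
in the rows $n_m\le n\le n_{m+1}$.

\emph{Step 2: the recent obstacles.} For a site $x$, choose $m'\le m$ with $n_{m'}<n\le n_{m'+1}$ and set $\bar Z(x)=Z^{m'}(x)$. We have
\[
Z=Z^{m'}+\sum_jK_j,
\]
where the $K_j$ are the kicks of the obstacles $z_j$ in the slabs $m',\dots,m$. Write $d_j=d(x,z_j)$ and let $w_j$ be the weight centred at $z_j$. We include $|Z/\bar Z-1|\le\epsilon_1/10$ in the induction hypothesis. Then (T1), Proposition \ref{prp:kick}(i) and Lemma \ref{lem:K0} give
\[
\frac{|K_j(x)|}{\bar Z(x)}\le C'd_j^{-1}w_j,\qquad \frac{[K_j]_{x,r}}{\bar Z(x)}\le C'r\,d_j^{-2}w_j\quad\text{for }1\le r\le d_j .
\]
The constant $C'$ depends on $C_2$ but not on $C_1$. If $d_j\le N^{3/10}$, we also have $|K_j(x)|\le8(\lambda+1)\delta\bar Z(x)$.

At most $2J$ obstacles have $d_j\le N^{3/10}$. For the others, a dyadic decomposition together with (C1) and (C3) gives
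\[
\sum d_j^{-1}w_j\lesssim N^{-3/10}+\ell^2/N\lesssim N^{-1/5},\qquad \sum d_j^{-2}w_j\lesssim N^{-3/5}+\ell/N\lesssim N^{-3/5}.
\]
In view of \eqref{eq:old}, this proves (T2) with $C_1=4JC'$. It also shows that
\begin{equation}\label{eq:Zbar}
|Z/\bar Z-1|\le\min\big\{16J(\lambda+1)\delta,\ 2JC'\dd^{-1}\big\}+N^{-1/6}\le\epsilon_1/10 .
\end{equation}

It remains to bound the variation of $\log\bar Z$ over a parabolic distance $2\ell$. By Step 1, the continuous part is $\lesssim\ell s_1+\ell^2s_2\lesssim N^{-1/5}$. The jumps at the rows $n_{m'}$ consist of $\lesssim\ell^3/N$ relevant kicks, each of relative size $C/\ell$. They also contribute $\lesssim N^{-1/5}$. Together with \eqref{eq:Zbar}, this gives (T1) and \eqref{eq:ZW}.
\end{proof}

\section{The Mean Effect of a Slab}\label{sec:slab}

Throughout this section $m$ is good and $(m+1)L\le cTN^2$. We write $Z=e^{-\kappa mL}Z^m$, and we let $\dd$ and $b$ refer to the obstacles of $Z^m$. The effect of slab $m$ is the function on $\Z_N$ given by
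\[
\mathcal K_m=e^{-\kappa mL}\big(Z^{m+1}-Z^m\big)_{n_{m+1}}.
\]
We set $\mathcal K_m=0$ if the slab violates (C3). The norm of $\ell^1(\Z_N)$ is denoted by $\|\cdot\|_1$.

\begin{prop}\label{prp:mean}
There is a deterministic number $\mathsf k=\rho L(\alpha+o(1))$, independent of $m$, $A$ and $\kappa$, such that
\[
\E[\mathcal K_m\mid\mathcal F_m]=\mathsf k\,Z_{n_{m+1}}+\Delta\Gamma_m+\mathcal E_m,
\]
where
\[
\|\mathcal E_m\|_1\lesssim\sqrt L/N,\qquad \|\Gamma_m\|_\infty\lesssim LN^{-1/5},\qquad \|\nabla\Gamma_m\|_\infty\lesssim LN^{-23/30}.
\]
\end{prop}

We first record two sums. For $mL-L\le n\le n_{m+1}$, set $i(n)=\max\{n-mL,1\}$ and $\varepsilon_n=i(n)^{-1/2}+N^{-1/9}$. Each row holds $\lesssim1$ marks, and $\sum_yd(x,z)^{-4}\le C(1+|n-n_z|)^{-3/2}$. This gives the first of the bounds
\begin{equation}\label{eq:sums}
\sum_yb(n,y)^2\lesssim\varepsilon_n,\qquad \|G(Z)_n\|_1\lesssim\varepsilon_n/i(n).
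\end{equation}
The second follows from the first by (T2) and Lemma \ref{lem:nf} with $r^2=i(n)$. The sum of $\varepsilon_n$ over the rows of the slab is $O(\sqrt L)$.

We write $\mathcal K(z)$ and $\mathcal K(z,z')$ for the value of $\mathcal K_m$ when the indicated sites are the only marks in the slab. Two sites are \emph{linked} if their columns are at most $\ell\log^2N$ apart. Sums over $z$ and $z'$ run over the sites of the slab that can be marked. A \emph{kernel} is a deterministic even function $Q$ on $\Z_N$ with $|Q|\lesssim\ell^{-1}$ that is negligible outside an interval $|y|\lesssim\ell$.

\begin{lem}\label{lem:cluster}
Let $\mathcal I(z,z')=\mathcal K(z,z')-\mathcal K(z)-\mathcal K(z')$. Then
\[
\Big\|\E[\mathcal K_m\mid\mathcal F_m]-p\sum_z\mathcal K(z)-p^2\sum_{\{z,z'\}\ \mathrm{linked}}\mathcal I(z,z')\Big\|_1\lesssim L^3N^{-6/5}.
\]
\end{lem}
\begin{proof}
The event that (C3) fails contributes $O(N^{-10})$. Outside this event, the marks split into linked clusters of at most $J$ elements. A kick has a negligible norm $\beta$ when viewed from a site that is not linked to it. We apply Proposition \ref{prp:kick}(ii) successively to the members of a cluster. This shows that their kicks change negligibly when the other clusters are removed. Hence $\mathcal K_m$ is additive over the clusters, up to a negligible error.

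For a cluster of one or two marks, the expansion into single and pair terms is exact. For a larger cluster, its error is at most $C_A$ in $\ell^1$. The expected number of larger clusters is $\lesssim L(L\ell/N)^2$.
\end{proof}

\begin{lem}\label{lem:single}
Let $n\in M\Z$ be a row of the slab and write $n'=n-\lceil\log^2N\rceil$. There is a kernel $Q_n$ with $\sum_yQ_n(y)=\alpha+o(1)$ such that
\[
\Big\|\sum_{y_0}\mathcal K(n,y_0)-Q_n*Z_{n'}\Big\|_1\lesssim\varepsilon_n .
\]
\end{lem}
\begin{proof}
Let $\Lambda_{y_0}$ be the map $\Lambda$ centred at $(n,y_0)$ and evaluated in row $n_{m+1}$. By Proposition \ref{prp:kick}(iii) and \eqref{eq:sums}, we may replace each $\mathcal K(n,y_0)$ by $\Lambda_{y_0}[Z]$.

Let $Z^\circ$ be the field that equals $H^jZ_{n'}$ in row $n'+j$ for $j\ge0$, and that vanishes in the earlier rows. Set $Y=Z-Z^\circ$. From row $n'$ on, $Y$ is generated by the source $G(Z)$. By \eqref{eq:sums}, this source has $\ell^1$ norm $\lesssim\varepsilon_nr(k)^{-2}$ in row $n+k$. Thus \eqref{eq:heat} gives
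\[
r^{i+2j}\|\nabla^i\partial^jY_{n+k}\|_1\lesssim\varepsilon_nr,\qquad 0\le i+2j\le3,\quad n+k>n' .
\]
In the rows up to $n'$ the weight $w$ is negligible. It follows that every signed sum $\sum_{y_0}\pm Y(\cdot,\cdot+y_0)$ has norm $\beta\lesssim\varepsilon_n$. We apply the bound on $\Lambda$ to such sums, choosing the signs separately for each offset $y-y_0$. This yields $\sum_{y_0}\|\Lambda_{y_0}[Y]\|_1\lesssim\varepsilon_n$.

The map $Z_{n'}\mapsto\sum_{y_0}\Lambda_{y_0}[Z^\circ]$ is linear and commutes with translations and reflections. It is therefore the convolution with an even function $Q_n$. To bound $Q_n$, take $Z_{n'}$ to be the unit mass at $y=0$. By \eqref{eq:heat}, the norm $\beta(Z^\circ)$ viewed from $(n,y_0)$ is then $\lesssim(1+|y_0|)^{-2}$, and it is negligible for $|y_0|\ge\ell\log^3N$. So $Q_n$ is a kernel. Taking $Z_{n'}=1$ instead shows that its sum is $\sum_yK_0(n_{m+1}-n,y)$ up to a negligible error, and this tends to $\alpha$.
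\end{proof}

\begin{lem}\label{lem:pair}
There are kernels $Q'_n$ with $\sum_y|Q'_n(y)|\lesssim L\ell/N$ such that
\[
\Big\|p^2\sum_{\{z,z'\}\ \mathrm{linked}}\mathcal I(z,z')-p\sum_nQ'_n*Z_n\Big\|_1\lesssim L^2N^{-11/10}.
\]
Here $n$ runs over the rows of the slab that lie in $M\Z$.
\end{lem}
\begin{proof}
Let $z$ and $z'$ be linked, with $n_z\le n_{z'}$, and write $d=d(z,z')$. We join the two sites by a path that runs up their columns to the row $n_{z'}+\lfloor\min\{d,\ell\}^2\rfloor$ and crosses over there. Summing (T2) along this path and using \eqref{eq:bb}, we find
\[
|Z(z)-Z(z')|\lesssim d\,\big(b(z)+b(z')\big).
\]
Let $K$ be the kick of $z$. By Proposition \ref{prp:kick}(i), the field $Y=K-Z(z')K_0(\cdot-z)$ obeys $\|Y\|_{x,r}\lesssim d(b(z)+b(z'))r^{-1}w^5$ in coordinates centred at $z$. Let $w'$ be the weight centred at $z'$. We have $ww'/r\le C/d$ at every site. Viewed from $z'$, we therefore have $\beta(Y)\lesssim b(z)+b(z')$.

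Together with \eqref{eq:beta}, this shows that $(Z+K)/Z(z')$ and $1+K_0(\cdot-z)$ differ by $\lesssim b(z)+b(z')$ in the norm $\beta$ centred at $z'$. Both fields are tame by Proposition \ref{prp:apr}. Parts (i) and (ii) of Proposition \ref{prp:kick} now give
\[
\|\mathcal I(z,z')-Z(z')\mathcal I_0(z,z')\|_1\lesssim b(z)+b(z'),
\]
where $\mathcal I_0$ is the deterministic value of $\mathcal I$ for $Z\equiv1$. If the two marks are less than $M$ apart, then $\mathcal I=-\mathcal K(z)-\mathcal K(z')$, and the same bound follows from (i) alone.

Each site is linked to $\lesssim L\ell$ others, and \eqref{eq:sums} gives $\sum_zb(z)\lesssim L\sqrt N$. The total error is thus $\lesssim p^2L^2\ell\sqrt N$, as claimed. We let $Q'_n=p\sum_z\mathcal I_0(z,(n,0))$, where $z$ runs over the linked sites with $n_z\le n$, and the sites with $n_z=n$ are given the weight $\frac12$. This is a kernel, since $|\mathcal I_0|\le C/\ell$.
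\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:mean}]
By the three lemmas, the conditional expectation is a sum of $2L/M$ terms of the form $p\,Q*Z_n$, up to an error $\lesssim\sqrt L/N$ in $\ell^1$. Consider one of these terms. Write $\bar Q=\sum_yQ(y)$ and $j=n_{m+1}-n$.

The kernel $Q-\bar QH^j$ is even and has sum zero. Up to a negligible error it therefore equals $\Delta\tilde Q$, where $\tilde Q$ is supported in $|y|\lesssim\ell$ and satisfies $|\tilde Q|\lesssim\ell$ and $|\nabla\tilde Q|\lesssim1$. By \eqref{eq:sums} we also have $\|H^jZ_n-Z_{n_{m+1}}\|_1\lesssim\varepsilon_n$. The decomposition thus holds with
\[
\mathsf k=p\sum\bar Q,\qquad \Gamma_m=p\sum\tilde Q*Z_n .
\]
The kernels depend only on the position of the row within the slab, so $\mathsf k$ does not depend on $m$.

We have $|\tilde Q*Z_n|\lesssim\ell^2$. By \eqref{eq:ZW}, \eqref{eq:good} and (C1), the average of $|Z_n-W_m(y)|$ over the support of $\tilde Q(y-\cdot)$ is $\lesssim N^{-1/6}$. Since $\nabla\tilde Q$ has sum zero, we obtain $|\nabla\tilde Q*Z_n|\lesssim\ell N^{-1/6}$. The bounds on $\Gamma_m$ follow.
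\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:pf}

We fix $\kappa$ by $e^{\kappa L}=1+\mathsf k$, so that $\kappa=\rho(\alpha+o(1))$. Let $m_T=\lfloor cTN^2/L\rfloor$. Let $m_*$ be the first index that is not good, or $m_T$ if that is smaller. This is a stopping time.

For $m<m_*$ we write $\mathcal R_m=e^{-\kappa mL}Z^m_{n_{m+1}}-H^LW_m$. By \eqref{eq:Gsmall} we have $\|\mathcal R_m\|_\infty\le C_ALs_1s_3$. The definitions and Proposition \ref{prp:mean} give
\begin{align}
W_{m+1}&=H^LW_m+\mathcal R_m+e^{-\kappa L}\big(\mathcal K_m-\mathsf k(H^LW_m+\mathcal R_m)\big)\label{eq:W1}\\
&=H^LW_m+\mathcal R_m+e^{-\kappa L}\big(\mathcal M_m+\Delta\Gamma_m+\mathcal E_m\big),\label{eq:W2}
\end{align}
where $\mathcal M_m=\mathcal K_m-\E[\mathcal K_m\mid\mathcal F_m]$ and $W_0=1$.

We compare $W$ with a simpler process. Let $I_z$ be the indicator of the event that $z$ is marked, and let $\phi_A(v)=\min\{v_+,A\}$. We set $\hat W_0=1$ and
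\begin{equation}\label{eq:What}
\hat W_{m+1}=H^L\hat W_m+e^{-\kappa L}\sum_{z\text{ in slab }m}(I_z-p)\,X_m(y_z)\,K_0(n_{m+1}-n_z,\cdot-y_z).
\end{equation}
Here $X_m=W_m$ for $m<m_*$ and $X_m=\phi_A(\hat W_m)$ otherwise.

\begin{lem}\label{lem:close}
With probability tending to one, we have for all $m\le m_*$ that
\[
\|\nabla W_m\|_\infty\le s_1,\qquad \|\nabla^3W_m\|_\infty\le s_3,\qquad \|W_m-\hat W_m\|_\infty\le N^{-1/300}.
\]
\end{lem}
\begin{proof}
We iterate \eqref{eq:W1} or \eqref{eq:W2}, so that the terms from slab $m-1-i$ are acted on by $H^{iL}$. Write $\varrho^2=\ell^2+iL$. By Proposition \ref{prp:kick}(i) and \eqref{eq:heat}, a kick from that slab contributes at most
\begin{equation}\label{eq:az}
C_A\,\varrho^{-1-j}e^{-\gamma|y-y_z|/\varrho}
\end{equation}
to $\nabla^jW_m(y)$, for $0\le j\le3$. By (C3), the whole slab contributes at most $C_A\ell^{-1-j}$.

\emph{Third differences.} We use \eqref{eq:W1}. On the event (C1), the sum of \eqref{eq:az} over all marks is $\lesssim(N\ell)^{-1}\lesssim N^{-7/5}$ for $j=3$. The terms $\mathsf kH^LW$ contribute $\lesssim Ls_1/N$, and the terms $\mathcal R$ contribute $\lesssim Ls_1s_3$. All three bounds are $o(s_3)$.

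\emph{The drift.} From now on we use \eqref{eq:W2}. By \eqref{eq:heat} and Proposition \ref{prp:mean}, the terms $\mathcal R$, $\Delta\Gamma$ and $\mathcal E$ contribute to $\|W_m\|_\infty$ and to $\|\nabla W_m\|_\infty$, respectively, at most
\[
\lesssim N^2s_1s_3+LN^{-1/5}+L^{-1/2}\qquad\text{and}\qquad\lesssim Ns_1s_3+LN^{-23/30}+\sqrt L/N .
\]
The first expression is $\lesssim N^{-1/200}$ and the second is $\lesssim N^{-3/4}$.

\emph{First differences.} Freedman's inequality \cite{Fr} concerns martingales that start at zero, have increments bounded by $B$, and have predictable variance at most $V$. It states that the modulus of such a martingale exceeds $t$ with probability at most $2\exp(-t^2/(2V+2Bt))$. For the contribution of $\mathcal M$ to $\nabla W_m(y)$, the bound \eqref{eq:az} gives $B\le C_AN^{-4/5}$ and
\[
V\le C_A\sum_i\big(pL\varrho^{-3}+p^2L^2\varrho^{-2}\big)\lesssim N^{-7/5}.
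\]
We take $t=s_1/2$ and use a union bound over $(m,y)$.

\emph{Comparison with $\hat W$.} For $m<m_*$ define
\[
\mathcal K'_m=\mathcal K_m-\sum_zI_zW_m(y_z)K_0(n_{m+1}-n_z,\cdot-y_z)
\]
if the slab obeys (C3), and $\mathcal K'_m=0$ otherwise. On the event (C3), the noise terms in \eqref{eq:W2} and \eqref{eq:What} differ by $e^{-\kappa L}(\mathcal K_m'-\E[\mathcal K'_m\mid\mathcal F_m])+O(N^{-10})$.

By \eqref{eq:ZW} and Proposition \ref{prp:kick}(i), the contribution of a mark to $\mathcal K'_m$ obeys \eqref{eq:az} with an extra factor $N^{-1/10}$, unless another mark lies within parabolic distance $N^{1/10}$. The expected fraction of such exceptional marks is $\lesssim N^{-7/10}$. Freedman's inequality thus applies with $B\le C_A/\ell$ and
\[
V\lesssim\sum_iL^2N^{-1/5}\varrho^{-2}\lesssim LN^{-1/5}.
\]
The choice $t=N^{-1/20}$ completes the proof.
\end{proof}

We view $\hat W_m(y)$ as a function of $(mL/(cN^2),y/N)\in[0,T]\times\mathbb T$. We interpolate linearly and keep it constant after $m_T$.

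\begin{lem}\label{lem:conv}
The functions $\hat W$ converge in law in $C([0,T]\times\mathbb T)$ to the solution of
\[
\partial_t\mathcal Z_A=\partial_y^2\mathcal Z_A+\sigma\phi_A(\mathcal Z_A)\dot{\mathcal W},\qquad \mathcal Z_A(0,\cdot)=1 .
\]
\end{lem}
\begin{proof}
Consider two distinct grid points at macroscopic parabolic distance $\mathfrak d$, so that $\mathfrak d\ge1/N$. The increment of $\hat W$ between them is a martingale sum $\sum_z(I_z-p)X(z)a_z$, with $0\le X\le A$ and deterministic coefficients $a_z$. The heat kernel bounds and Lemma \ref{lem:K0} give $p\sum a_z^2\le C_A\mathfrak d^{1/2}$ and $\max|a_z|\le C_A/\ell\le C_A\mathfrak d^{1/4}$. By the Burkholder--Rosenthal inequality, the $q$-th moment of the increment is $O(\mathfrak d^{q/4})$ for every $q\ge2$. Hence the laws of $\hat W$ are tight.

Let $\varphi\in C^\infty(\mathbb T)$ and write $\langle\hat W_m,\varphi\rangle=N^{-1}\sum_y\hat W_m(y)\varphi(y/N)$. One slab corresponds to the macroscopic time $t_L=L/(cN^2)$. By \eqref{eq:What}, the increment of $\langle\hat W_m,\varphi\rangle$ has conditional mean
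\[
t_L\big(\langle\hat W_m,\varphi''\rangle+o(1)\|\hat W_m\|_\infty\big).
\]
The profile $K_0$ has width $\ell\ll N$ and sum $\alpha+o(1)$. The conditional variance is therefore
\[
\frac{pL}{MN}\big(\alpha^2\langle X_m^2,\varphi^2\rangle+o(1)\big)=t_L\big(\sigma^2\langle X_m^2,\varphi^2\rangle+o(1)\big).
\]

Lemma \ref{lem:close} shows that $X_m-\phi_A(\hat W_m)\to0$ uniformly, in probability. For every limit point $\hat{\mathcal Z}$, the process $\langle\hat{\mathcal Z}_t,\varphi\rangle-\int_0^t\langle\hat{\mathcal Z},\varphi''\rangle$ is thus a continuous martingale with quadratic variation $\sigma^2\int_0^t\langle\phi_A(\hat{\mathcal Z})^2,\varphi^2\rangle$. A solution of this martingale problem is a weak solution of the stated equation \cite{KS}. That equation has a unique solution, because $\phi_A$ is Lipschitz continuous \cite{Wa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
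The processes $\mathcal Z_A$ and $\mathcal Z$ coincide until they exceed $A$. Since $\mathcal Z$ is continuous and positive, the probability that $2/A<\mathcal Z_A<A/2$ on $[0,T]\times\mathbb T$ tends to one as $A\to\infty$.

Suppose that $\hat W$ obeys these two bounds, that (C1)--(C3) hold, and that the conclusions of Lemma \ref{lem:close} hold. Then $m_*$ is good, and so $m_*=m_T$. We let $\mathfrak h_N$ be the interpolation of $\lambda^{-1}\log W_m$ if all $W_m$ with $m\le m_T$ exist, and zero otherwise. This function does not depend on $A$. Lemmas \ref{lem:close} and \ref{lem:conv} give (ii) when we let $N\to\infty$ and then $A\to\infty$.

We define $c_N$ by $c/c_N=1-\kappa/\lambda$, which gives \eqref{eq:speed}. If $m_T$ is good and (C3) holds, then Proposition \ref{prp:apr} applies to the solution $Z^\omega$ that contains all the obstacles. Let $x$ be a site as in (i). Proposition \ref{prp:red}(iv) gives
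\[
c\Big(\frac n{c_N}-\tau(x)\Big)=\lambda^{-1}\log\big(e^{-\kappa n}Z^\omega(x)\big).
\]
We have $\kappa L\to0$, and $\dd(x)\to\infty$ uniformly over these sites. Hence (i) follows from \eqref{eq:ZW} and the equicontinuity provided by (ii).
\end{proof}

\section{Discussion}\label{sec:disc}

We have shown that the entire solution for one obstacle determines the large-scale law of a front among many. It does so through the single number $\alpha$, which fixes both the first correction to the speed and the strength of the noise. For inhibitory sites we have $\lambda>0$ and $\alpha<0$, so the limit is the full nonlinear stochastic equation. For holes we have not determined the sign of $\alpha$, nor excluded that it vanishes. A hole speeds up the site on its upstream side and delays the site on its downstream side, so the two effects compete. If $\alpha=0$, then Theorem \ref{thm:main} states that the front stays flat on the time scale $N^2$.

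Several restrictions remain. The spacing $M$ ensures that the front has almost recovered from one obstacle before it meets the next. Without it one would have to treat tight clusters of holes, for which (HU) may fail. We used the reflection symmetry twice: to remove the third order terms in Lemma \ref{lem:nf}, and to remove the first moments of the kernels in \S\ref{sec:slab}. For oblique waves we expect the same limit in a frame that drifts along the front, but these terms would have to be analysed.

Our theorem is set on a cylinder whose circumference is comparable to $1/\rho$, and it concerns the limit $\rho\to0$. We have not treated the whole plane. The prediction that the front has fluctuations of order $t^{1/3}$ at a fixed density also remains open.

\end{document}
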